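\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\rmre}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Uniform stability of Oseen vortices]{Stability of Oseen vortices under perturbations with polynomial tail, uniformly in the Reynolds number}
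\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stability estimates for the Lamb--Oseen vortex that are uniform in the circulation Reynolds number $\al$ have so far relied on Gaussian localization of the perturbation. We remove this requirement and find the exact polynomial weight that replaces it. For $m>2$ the vortex is nonlinearly asymptotically stable in $L^2(m)$, with constants independent of $\al$, on a ball of radius proportional to $(1+|\al|)^{1/4}$. For $1<m\le2$ the same holds up to a translation, and the translation is necessary: the linearized flow has transient growth of exact order $|\al|^{1-m/2}$ if $m<2$, and $(\log|\al|)^{1/2}$ if $m=2$. We also prove a space-time inviscid damping estimate on this ball, for which the exponent $1/4$ is optimal.
\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction}
In the self-similar variables $\xi=x/\sqrt t$, $\tau=\log t$, the vorticity of a planar incompressible fluid of unit viscosity solves
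\begin{equation}\label{NS}
\pa_\tau\om+u\cdot\na\om=L\om,\qquad L=\Delta+\tfrac12\xi\cdot\na+1,\qquad u=\frac{\xi^\perp}{2\pi|\xi|^2}*\om .
\end{equation}
Let $(r,\theta)$ be polar coordinates for $\xi\in\R^2$, and set
\[
G=\frac1{4\pi}e^{-r^2/4},\qquad v^G=\Om(r)\xi^\perp,\qquad \Om(r)=\frac{1-e^{-r^2/4}}{2\pi r^2}.
\]
For every $\al\in\R$ the Oseen vortex $\om=\al G$, $u=\al v^G$ is a steady solution of \eqref{NS}. The parameter $\al$ is the circulation Reynolds number. For $\om=\al G+w$ and $u=\al v^G+v$ the equation becomes
\begin{equation}\label{pert}
\pa_\tau w+\al\Lambda w+v\cdot\na w=Lw,\qquad w(0)=w_0,
\end{equation}
where
\[
\Lambda w=v^G\cdot\na w+v\cdot\na G .
\]

We use the following notation. With $\jb{\xi}=(1+|\xi|^2)^{1/2}$, the spaces $H^s(m)$ and $L^2(m)=H^0(m)$ have the norms
\[
\|w\|_{m,s}=\|\jb{\xi}^mw\|_{H^s(\R^2)},\qquad \|w\|_m=\|w\|_{m,0}.
\]
If $m>1$, then $L^2(m)\subset L^1$, and $L^2_0(m)$ denotes the subspace of functions with zero integral. Restricting to this subspace only fixes the value of $\al$. We write $w_\rad$ for the angular average of $w$, put $w_{\ne}=w-w_\rad$, and denote the corresponding velocities by $v_\rad$ and $v_{\ne}$. For functions with zero angular average we define
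\[
[w]_m=\|\jb{\xi}^{m-2}w\|_{\dot H^{-1}(\R^2)},\qquad\text{so that}\quad [w_{\ne}]_2=\|v_{\ne}\|_{L^2}.
\]
Given $m>1$, we fix a decay rate $\mu$ by
\begin{equation}\label{mu}
\mu=\tfrac12\quad\text{if }m>2,\qquad 0<\mu<\tfrac{m-1}2\quad\text{arbitrary if }1<m\le2.
\end{equation}

For $m>1$ and initial data in $L^2(m)$, equation \eqref{NS} has a unique global solution in $C([0,\infty);L^2(m))$, see \cite{GW1,GW2}. By the usual energy estimate it belongs to $L^2(0,T;H^1(m))$ for all finite $T$. Our first result controls this solution uniformly in $\al$.

\begin{theorem}\label{main}
Let $m>1$ and let $\mu$ satisfy \eqref{mu}. There are $\ep_0>0$ and $C>0$, depending only on $m$ and $\mu$, with the following property. For every $\al\in\R$ and every $w_0\in L^2_0(m)$ with
\begin{equation}\label{small}
\|w_0\|_m\le\ep_0\jb{\al}^{1/4},
\end{equation}
the solution of \eqref{NS} with initial value $\al G+w_0$ satisfies
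\begin{equation}\label{orbital}
\|\om(\tau,\cdot+q(\tau))-\al G\|_m\le Ce^{-\mu\tau}\|w_0\|_m,\qquad \tau\ge0,
\end{equation}
for some $C^1$ curve $q$ in $\R^2$. If $m>2$, no translation is needed:
\begin{equation}\label{stab}
\|\om(\tau)-\al G\|_m\le Ce^{-\tau/2}\|w_0\|_m,\qquad\tau\ge0.
\end{equation}
If $m>3$ and $\int\xi w_0\,d\xi=0$, then in addition
\begin{equation}\label{damp}
\jb{\al}\int_0^\infty\|v_{\ne}(\tau)\|_{L^2}^2\,d\tau\le C\|w_0\|_m^2 .
\end{equation}
\end{theorem}

The second result gives the size of the linearized semigroup for all $m>1$. Define
\[
\ga_m(\al)=\begin{cases}\jb{\al}^{1-m/2},&1<m<2,\\ (\log(2+|\al|))^{1/2},&m=2,\\ 1,&m>2.\end{cases}
\]

\begin{theorem}\label{linear}
Let $m>1$ and let $\mu$ satisfy \eqref{mu}. There is $C>0$ such that, for all $\al\in\R$, the operator norms in $L^2_0(m)$ obey
\[
\|e^{\tau(L-\al\Lambda)}\|\le C\ga_m(\al)e^{-\mu\tau}\quad(\tau\ge0),\qquad
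\sup_{0\le\tau\le1}\|e^{\tau(L-\al\Lambda)}\|\ge C^{-1}\ga_m(\al).
\]
\end{theorem}

The semigroup is the derivative of the nonlinear flow at $\al G$. Hence, for $1<m\le2$, no bound $\sup_\tau\|\om(\tau)-\al G\|_m\le C\|w_0\|_m$ holds with $C$ independent of $\al$, even on balls whose radius depends on $\al$. The condition $m>2$ in \eqref{stab} is therefore sharp. The third result concerns the exponent in \eqref{small}.

\begin{theorem}\label{sharp}
Let $m>3$ and $\beta>1/4$. For large $\al$ there are $w_0^\al\in C_c^\infty(\R^2)$, with zero integral and zero first moments, such that $\|w_0^\al\|_m=o(\al^\beta)$ and the solutions of \eqref{pert} satisfy
\[
\frac{\al}{\|w_0^\al\|_m^2}\int_0^1\|v_{\ne}(\tau)\|^2_{L^2}\,d\tau\longrightarrow\infty\qquad\text{as }\al\to\infty .
\]
\end{theorem}

\begin{remark}
Theorem \ref{sharp} shows that the exponent $1/4$ is optimal for \eqref{damp}. We do not claim that it is optimal for \eqref{orbital} or \eqref{stab} alone.
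\end{remark}

The stability theory of Oseen vortices in $L^2(m)$ is due to Gallay and Wayne \cite{GW1,GW2}. They proved that these vortices attract all solutions with integrable vorticity, and they obtained \eqref{stab} for $m>2$ with a constant and a radius that depend on $\al$. For recent estimates on the linearized flow in $L^1$ at a given $\al$, see Dalibard and Gallay \cite{DG}.

Much more is known in the Gaussian space $X=L^2(\R^2,G^{-1}d\xi)$, where $L$ is self-adjoint and $\Lambda$ is skew-symmetric. There the term $\al\Lambda$ drops out of the energy identity, which gives stability on a ball independent of $\al$, see Gallay and Rodrigues \cite{GR} and Gallay \cite{Ga1}. Gallay and \v Sver\'ak \cite{GS} gave a second proof by Arnold's method, again with a weight of Gaussian growth. After work of Maekawa \cite{Ma} and Deng \cite{De}, Li, Wei and Zhang \cite{LWZ} proved the sharp pseudospectral bound in $X$. Gallay \cite{Ga2} used it to obtain stability, together with an accelerated decay of $w_{\ne}$, on a ball in $X$ of radius $c\jb{\al}^{1/6}/\log(2+|\al|)$.

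The survey of Gallay and Maekawa \cite[Proposition 2.5 and Remark 2.6]{GM} states local stability for all $m>2$, but uniformity in $\al$ only for the Gaussian weight. In \cite[Section 1]{Ga2} it is remarked that the use of $X$ seems necessary for uniform results. Theorems \ref{main} and \ref{linear} settle this question in the scale $L^2(m)$. The ball \eqref{small} is also larger than the one in \cite{Ga2}, both in radius and because its norm is weaker. The accelerated exponential rate of \cite{Ga2} has no analogue in $L^2(m)$, where the essential spectrum of $L-\al\Lambda$ does not depend on $\al$ \cite{GW2}. Estimate \eqref{damp} takes its place.

The obstacle in $L^2(m)$ is the nonlocal term $\al v\cdot\na G$. It is of size $\al$ and has no symmetry in this space. We split the solution of the linearized equation into a part with polynomial tail, which carries the data and solves a damped equation, and a part in $X$, which starts from zero. This technique comes from kinetic theory. It goes back to Caflisch \cite{Caf} and was developed for polynomial weights by Gualdani, Mischler and Mouhot \cite{GMM}. We use it in the form of a system coupled through a cutoff, as in Cao, Duan and Li \cite[Section 3]{CDL}. Since $\na G$ is Gaussian, the whole nonlocal term can be placed in the second equation. Its source is then still of size $\al$. To compensate, we show that each of the two parts is of size $|\al|^{-1/2}$ in a weighted $L^2_\tau\dot H^{-1}$ norm. The coupling is bilinear in these two quantities, so no loss in $\al$ remains.

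For the first part the gain comes from a positive commutator with a singular integral operator. Such multipliers were used near Couette flow by Bedrossian, He, Iyer and Wang \cite{BHIW}. We construct one that is adapted to the degeneracy of $\Om'$ at both $0$ and $\infty$. For the second part we prove a resolvent estimate from $\dot H^1$ to $\dot H^{-1}$ that is uniform in $\al$ and in the spectral parameter. The passage from resolvent bounds to space-time bounds is Kato's \cite{Ka}. See \cite{CLWZ,CWZ} for this method and for critical layer estimates near shear flows, and \cite{BCV} for inviscid vortices. On the first angular mode, which contains the translations of the vortex, we use the wave operator of \cite{LWZ}.

\section{Preliminaries}
By reflection we assume $\al\ge0$ from now on. Constants in $\lesssim$ and $\approx$ may depend on the weight exponents and on $\mu$, but not on $\al$ or on time. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and write $\chi_R(r)=\chi(r/R)$.

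The Hilbert norms introduced above split orthogonally over the angular modes $f(r)e^{in\theta}$. Solutions are real, so it suffices to treat $n\ge0$. We identify a mode with its profile $f$, drop the factor $2\pi$, and write $\jb{\cdot,\cdot}$ and $\|\cdot\|$ for the product and norm of $L^2(r\,dr)$. On mode $n\ge1$,
\begin{equation}\label{modes}
\Lambda f=in(\Om f-g\psi),\qquad g=\tfrac12G,\qquad \psi=K_nf:=(-\Delta_n)^{-1}f,
\end{equation}
where $\Delta_n=\pa_r^2+r^{-1}\pa_r-n^2r^{-2}$. The restriction of $L$ is $L_n=\Delta_n+\frac r2\pa_r+1$. Moreover
\[
\|\psi\|_{\dot H^1}^2=\|\psi'\|^2+n^2\|\psi/r\|^2,\qquad \|\psi\|_{L^\infty}\lesssim\|\psi\|_{\dot H^1},\qquad \|K_nf\|_{\dot H^1}=[f]_2 .
\]
If $k$ and $rk'$ are bounded, multiplication by $k(r)$ is bounded on $\dot H^{\pm1}$, uniformly in $n\ge1$. In particular
\begin{equation}\label{mono}
[f]_{m'}\lesssim[f]_m\lesssim\|f\|_m\qquad(m'\le m).
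\end{equation}

We recall from \cite{GW2} that $\Lambda$ is skew-symmetric in $X$, as is also visible from \eqref{modes}, and that $G^{-1/2}LG^{1/2}=\Delta-\frac{r^2}{16}+\frac12$. Thus $-L$ is self-adjoint in $X$ with eigenvalues $0,\frac12,1,\dots$, and the first two eigenspaces are spanned by $G$ and by $\pa_1G,\pa_2G$. Its form domain $Y$ has the norm
\[
\|w\|_Y=\|\na(G^{-1/2}w)\|_{L^2}+\|\jb{\xi}G^{-1/2}w\|_{L^2}.
\]
It embeds compactly into $X$ and continuously into every $H^1(m)$. Since $\mu\le\frac12$,
\begin{equation}\label{coerX}
\jb{(L+\mu)w,w}_X\le-c\|w\|_Y^2\qquad\text{if }w\perp G,\ \pa_1G,\ \pa_2G\text{ in }X .
\end{equation}

\begin{lemma}\label{lem:tail}
There are $A,R_*>0$, depending only on $m$ and $\mu$, such that $\CA=A\chi_{R_*}$ satisfies
\[
\rmre\int\jb{\xi}^{2m}\,\bar w\,(L+\mu-\CA)w\,d\xi\le-c\|w\|_{m,1}^2 .
\]
\end{lemma}
\begin{proof}
With $\rho=\jb{\xi}^{2m}$, integration by parts gives
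\[
\rmre\int\rho\bar wLw=-\int\rho|\na w|^2+\int\Big(\frac{\Delta\rho}2-\frac{\xi\cdot\na\rho}4+\frac\rho2\Big)|w|^2 .
\]
The bracket equals $\rho\,(\frac{1-m}2+O(\jb{\xi}^{-2}))$. Since $\mu<\frac{m-1}2$, it suffices to take $R_*$ and then $A$ large.
\end{proof}

The next lemma provides the positive commutator.

\begin{lemma}\label{lem:B}
For $m\in\R$ and $n\ge1$ there is a Hermitian form $B$ on mode $n$ such that, with constants depending only on $m$,
\begin{gather}
\rmre B(i\Om f,f)\ge c\,n[f]_m^2,\label{B1}\\
|B(f,f)|\lesssim\|f\|_m^2,\qquad |B(F,f)|\lesssim\|F\|_{m,-1}\|f\|_{m,1},\label{B2}\\
|B(\Phi,f)|\lesssim\|\jb{r}^{m+2}\Phi\|_{\dot H^1}[f]_m,\label{B3}\\
|\rmre B(L_nf,f)|\lesssim\|f\|_{m,1}^2 .\label{B4}
\end{gather}
\end{lemma}
\begin{proof}
Define a variable $y\in\R$ by
\[
\Om(r)=\frac{\Om(0)}{1+e^{2y}},\qquad\text{that is,}\qquad e^{2y}=S(r^2/4),\quad S(s)=\frac s{1-e^{-s}}-1 .
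\]
We have $S(0)=0$ and $\frac12\le S'\le1$. Hence $e^y\approx r$, and $a=r\,dy/dr$ satisfies $a\approx1$, $|ra'|\lesssim1$ and $|a-1|\lesssim\jb{r}^{-2}$. We note for later use that
\begin{equation}\label{Omdiff}
\Om'<0,\qquad|\Om(r)-\Om(s)|\approx\frac{|r^2-s^2|}{\jb{r}^2\jb{s}^2}.
\end{equation}
Let $H^1_n$ be $H^1(\R_y)$ with the norm $(\|h'\|_{L^2}^2+n^2\|h\|_{L^2}^2)^{1/2}$, and let $H_n^{-1}$ be its dual. Put
\[
h_f=e^y(1+e^{2y})^{m/2}f .
\]
Since $dy=ar^{-2}\,r\,dr$ and $2e^y\cosh y=1+e^{2y}$, the multiplier property stated before \eqref{mono} gives
\begin{equation}\label{equiv}
\begin{gathered}
\|f\|_m\approx\|h_f\|_{L^2},\qquad \|f\|_{m,1}\approx\|h_f\|_{L^2}+\|e^{-y}h_f\|_{H^1_n},\\
[f]_m\approx\|h_f/\cosh y\|_{H^{-1}_n},\qquad \|\jb{r}^{m+2}f\|_{\dot H^1}\approx\|h_f\cosh y\|_{H^1_n}.
\end{gathered}
\end{equation}

Let $Z$ be convolution with $-i\,\mathrm{p.v.}\,e^{-n|y|}/\sinh y$. It is a symmetric operator. For $|b|\le1$ the symbol of $e^{by}Ze^{-by}$ is
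\[
-2i\int_0^\infty e^{-ny}\,\frac{\sinh(by)\cos(\eta y)-i\cosh(by)\sin(\eta y)}{\sinh y}\,dy .
\]
It is bounded uniformly in $\eta$ and $n$. Indeed $|\sinh by|\le\sinh y$, the function $e^{-ny}y\cosh(by)/\sinh y$ has uniformly bounded variation and vanishes at infinity, and $\int_0^y\sin(\eta t)\,dt/t$ is uniformly bounded. Consequently $Z$ is bounded, uniformly in $n$, for the norms $\|h\|_{L^2}$ and $\|e^{\pm y}h\|_{H_n^1}$, and hence also for $\|h\cosh y\|_{H^1_n}$. Define
\[
B(f,\tilde f)=\int_\R Zh_f\;\overline{h_{\tilde f}}\,dy .
\]
Then \eqref{B2} and \eqref{B3} follow from \eqref{equiv} and duality.

As a function of $y$, $\Om$ satisfies
\[
\Om(y')-\Om(y)=\frac{\Om(0)\sinh(y-y')}{2\cosh y\cosh y'} .
\]
Thus $i(Z\Om-\Om Z)$ has the kernel $\Om(0)e^{-n|y-y'|}/(2\cosh y\cosh y')$. Since $(n^2-\pa_y^2)^{-1}$ has the kernel $e^{-n|y-y'|}/(2n)$, we get
\[
2\rmre B(i\Om f,f)=\Om(0)\,n\,\|h_f/\cosh y\|^2_{H_n^{-1}},
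\]
which proves \eqref{B1}.

In \eqref{B4}, the contribution of $\Delta_n+1$ is covered by \eqref{B2}. For the drift we write
\[
h_{rf'}=\pa_yh_f+(a-1)\pa_yh_f+O(|h_f|).
\]
The first term does not contribute to the real part, because $Z\pa_y$ is skew-symmetric. The other two are bounded in $L^2$ by $C\|f\|_{m,1}$, because $|a-1|\lesssim e^{-y}$.
\end{proof}

We also need three inequalities for the stream function.

\begin{lemma}\label{lem:hardy}
Let $n\ge2$. Then
\begin{equation}\label{ell}
\|\jb{r}^{-1}K_nf\|_{\dot H^1}\lesssim[f]_1 ,
\end{equation}
and there is $c_0\in(0,1)$ such that
\begin{equation}\label{H1}
\int_0^\infty\frac{g}{\Om}|\psi|^2r\,dr\le(1-c_0)\|\psi\|_{\dot H^1}^2 .
\end{equation}
For each $R_0$ there is $c_1>0$ such that, if $0<r_c\le R_0$ and $\psi(r_c)=0$,
\begin{equation}\label{H2}
\int_0^{r_c}\frac{g}{\Om-\Om(r_c)}|\psi|^2r\,dr\le(1-c_1)\|\psi\|_{\dot H^1}^2 .
\end{equation}
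\end{lemma}
\begin{proof}
Let $k=\jb{r}^{-1}$ and $\psi=K_nf$. Since $|k'|\le k/r$ and $n\ge2$,
\[
\rmre\jb{kf,k\psi}=\|k\psi\|_{\dot H^1}^2-\|k'\psi\|^2\ge\tfrac34\|k\psi\|^2_{\dot H^1}.
\]
This gives \eqref{ell}.

For every constant $\la$ we have $-\Delta_1(r(\Om-\la))=rg$. With $\la=\Om(r_c)$, the function $r(\Om-\la)$ is therefore a positive solution of $(-\Delta_1-g/(\Om-\la))\varphi=0$ on $(0,r_c)$. By the ground state substitution, this operator is nonnegative under Dirichlet conditions. So the left side of \eqref{H2} is at most
\[
\|\psi'\|^2+\|\psi/r\|^2\le\|\psi\|^2_{\dot H^1}-3\|\psi/r\|^2 .
\]
Next, Hardy's inequality on $(r_c/2,2r_c)$ gives the scale invariant bound
\begin{equation}\label{hardy}
\|\psi/(r-r_c)\|\lesssim\|\psi\|_{\dot H^1}\qquad\text{if }\psi(r_c)=0 .
\end{equation}
By \eqref{Omdiff}, $g/(\Om-\la)\le C_{R_0}/(r(r_c-r))$ on $(0,r_c)$. Hence the left side of \eqref{H2} is also at most $C\|\psi/r\|\|\psi\|_{\dot H^1}$. Since $\sup_{t\ge0}\min(1-3t^2,Ct)<1$, we obtain \eqref{H2}. The proof of \eqref{H1} is the same, with $\la=0$ and $g/\Om\lesssim r^{-2}$.
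\end{proof}

\section{Resolvent estimate in the Gaussian space}

\begin{lemma}\label{lem:res}
Let $j\ge3$, $n\ge2$, $\nu>0$ and $\la\in\R$. Suppose that $f\in Y$ and $\psi=K_nf$ satisfy
\begin{equation}\label{res}
i(\Om-\la)f-ig\psi-\nu(L_n+\mu)f=ig\phi+\nu H .
\end{equation}
Then, with a constant independent of $n$, $\nu$ and $\la$,
\[
[f]_j+\nu^{1/2}\|f\|_Y\lesssim\|\jb{r}^{-1}\phi\|_{\dot H^1}+\nu^{1/2}\|H\|_X .
\]
\end{lemma}

\begin{proof}
Call the right side $M$, and put
\[
N=\|\psi\|_{\dot H^1}=[f]_2,\qquad D=\nu^{1/2}\|f\|_Y,\qquad \Theta=D+M .
\]
With $U=\Om-\la$ and $Q=(L_n+\mu)f+H$, the equation reads
\begin{equation}\label{res2}
Uf=g(\psi+\phi)-i\nu Q,\qquad\text{and}\qquad \nu\|Q\|_{\dot H^{-1}}+\nu\|Q\|_{j,-1}\lesssim\nu^{1/2}\Theta .
\end{equation}
Take the real part of the product of \eqref{res} with $f$ in $X$. By \eqref{coerX},
\[
D^2\lesssim M[f]_3+MD .
\]
Next use Lemma \ref{lem:B} with weight $j$. Since $\rmre B(i\la f,f)=0$, equation \eqref{res2} gives $n[f]_j^2\lesssim(N+M)[f]_j+\Theta^2$. These two inequalities imply
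\begin{equation}\label{res3}
[f]_j\lesssim n^{-1}N+\Theta,\qquad \Theta\lesssim M+(MN)^{1/2}.
\end{equation}
It is therefore enough to prove
\begin{equation}\label{goal}
N\lesssim\Theta .
\end{equation}
As $N\lesssim[f]_j$, this follows from \eqref{res3} when $n$ exceeds some $n_0$. From now on $2\le n\le n_0$, and constants may depend on $n_0$. Also $N\lesssim\nu^{-1/2}D$, so we may assume $\nu\le\nu_0\le1$, with $\nu_0$ chosen below. We distinguish three ranges of $\la$.

\medskip
\noindent{\it Case 1. $\la\le\la_0$, with $\la_0>0$ small.}
Let $R\ge1$. Choose $\la_0=\la_0(R)\in(0,\Om(0))$ so that $U\ge(1-c_0/2)\Om$ on $[0,2R]$ for all $\la\le\la_0$. Split
\[
f=f_a+f_b,\qquad f_a=\chi_R\,g(\psi+\phi)/U .
\]
Then $\|f_a\|_{2,1}\le C_R(N+M)$ and $Uf_b=(1-\chi_R)g(\psi+\phi)-i\nu Q$. Lemma \ref{lem:B} with weight $2$ yields
\[
[f_b]_2^2\le\ep_R(N+M)[f_b]_2+C_R\Theta(\Theta+N),
\]
where $\ep_R\to0$ as $R\to\infty$, by the Gaussian decay of $g$. By \eqref{H1},
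\[
N^2=\rmre\jb{f_a+f_b,\psi}\le(1-c_0/2)N^2+C_RMN+[f_b]_2N .
\]
Fix $R$ with $\ep_R\le c_0/4$. Then $N\lesssim\Theta+(\Theta N)^{1/2}$, and \eqref{goal} follows. This also fixes $\la_0$, and we define $R_0$ by $\Om(R_0)=\la_0$.

\medskip
\noindent{\it Case 2. $\la=\Om(r_c)$ with $K\nu^{1/4}\le r_c\le R_0$, and $K$ large.}
Constants in this case do not depend on $K$. Put
\[
\de=(\nu/r_c)^{1/3},\qquad \ep=\de/r_c\le K^{-4/3}\le\tfrac18,\qquad \Theta_1=\Theta+\ep^{1/2}N .
\]
By \eqref{Omdiff},
\begin{equation}\label{Ubound}
|U|\approx|r^2-r_c^2|\jb{r}^{-2},\qquad |U'/U|\lesssim|r-r_c|^{-1}.
\end{equation}
In the critical layer $\ell_c=\{|r-r_c|\le2\de\}$, the Cauchy--Schwarz inequality and $\nu=\de^3r_c$ give
\begin{equation}\label{osc}
|f-f(r_c)|\lesssim\frac D{\de r_c},\qquad|\psi-\psi(r_c)|\lesssim\ep^{1/2}N,\qquad|\phi|\lesssim M .
\end{equation}

We first bound $f$ and $\psi$ at $r_c$. Fix a nonzero function $0\le b\in C_c^\infty((1,2))$ and let $\eta_\pm=(\de r_c)^{-1}b(\pm(r-r_c)/\de)$. Then
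\[
\|\eta_\pm\|_{\dot H^1}\lesssim\nu^{-1/2},\qquad\jb{1,\eta_\pm}\approx\jb{g,\eta_\pm}\approx1,\qquad \mp\jb{U,\eta_\pm}\approx\de r_c .
\]
Testing \eqref{res2} with $\eta_\pm$ and using \eqref{osc}, we find
\[
|f(r_c)\jb{U,\eta_\pm}-\psi(r_c)\jb{g,\eta_\pm}|\lesssim\Theta_1 .
\]
The coefficients of $f(r_c)$ in these two relations have opposite signs, while those of $\psi(r_c)$ have the same sign. Solving the system and using \eqref{osc} again, we obtain
\begin{equation}\label{layer}
\de r_c\sup_{\ell_c}|f|+|\psi(r_c)|\lesssim\Theta_1 .
\end{equation}

Fix $b_0\in C_c^\infty((\frac12,2))$ with $b_0(1)=1$, and set $\tilde\psi=\psi-\psi(r_c)b_0(r/r_c)$. Then
\[
\tilde\psi(r_c)=0,\qquad\|\tilde\psi\|_{\dot H^1}\lesssim N,\qquad\|\psi-\tilde\psi\|_{\dot H^1}\lesssim\Theta_1 .
\]
Let $\zeta=1-\chi(|r-r_c|/\de)$ and test \eqref{res2} with $\zeta\tilde\psi/U$. By \eqref{Ubound} and \eqref{hardy}, $\|\zeta\tilde\psi/U\|_{\dot H^1}\lesssim N/(\de r_c)$. So the contribution of $\nu Q$ is at most
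\[
C\nu^{1/2}\Theta N/(\de r_c)=C\ep^{1/2}\Theta N .
\]
The same two inequalities give
\[
\int\frac{g\,|\psi-\tilde\psi+\phi|\,|\tilde\psi|}{|U|}\,r\,dr\lesssim\Big\|\frac{g\jb{r}^2(\psi-\tilde\psi+\phi)}r\Big\|\,\Big\|\frac{\tilde\psi}{r-r_c}\Big\|\lesssim\Theta_1N .
\]
Finally, $|\jb{(1-\zeta)f,\tilde\psi}|\lesssim\Theta_1N$ by \eqref{layer}, and $\jb{f,\tilde\psi}=\|\tilde\psi\|_{\dot H^1}^2+O(\Theta_1N)$. Altogether,
\[
\|\tilde\psi\|_{\dot H^1}^2\le\int\frac{\zeta g}U|\tilde\psi|^2r\,dr+C\Theta_1N .
\]
Since $U<0$ for $r>r_c$, inequality \eqref{H2} yields $\|\tilde\psi\|_{\dot H^1}^2\lesssim\Theta_1N$. Hence
\[
N\lesssim\Theta_1\le\Theta+K^{-2/3}N,
\]
and \eqref{goal} follows once $K$ is fixed large enough.

\medskip
\noindent{\it Case 3. $\la\ge\Om(K\nu^{1/4})$.}
Let $d=2K\nu^{1/4}$, and choose $\nu_0$ so that $d\le1$. For $r\ge d$, \eqref{Omdiff} gives $-U\gtrsim r^2\jb{r}^{-2}$ and $|U'/U|\lesssim1/r$. Test \eqref{res2} with $(1-\chi_d)\psi/U$, whose $\dot H^1$ norm is $O(d^{-2}N)$. The term $g\psi$ contributes a nonpositive quantity, the term $g\phi$ contributes $O(MN)$, and the term $\nu Q$ contributes $O(\Theta N)$. Moreover
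\[
|\jb{\chi_df,\psi}|\lesssim d^2\|f/r\|\,\|\psi/r\|\lesssim K^2DN .
\]
Thus $N^2=\jb{f,\psi}\lesssim\Theta N$. The three cases cover all $\la\in\R$, so the lemma is proved.
\end{proof}

\section{Estimates for the linearized equation}
For $R\ge1$ define the truncated first moment
\[
P_R(w)=\int\xi\chi_R\,w\,d\xi .
\]
For $a\in\R^2$ we have $P_R(a\cdot\na G)=-\kappa_Ra$, where $\kappa_R=\frac14\int r^2\chi_RG\,d\xi\in[\kappa_1,1]$. Put
\[
z(w)=-P_1(w)/\kappa_1,\qquad w^\flat=w-z(w)\cdot\na G .
\]
The projection $w\mapsto w^\flat$ annihilates $\pa_1G$ and $\pa_2G$, and it changes only the modes $\pm1$. Since $\xi\chi_1\in C_c^\infty$, it is bounded for all the norms $\|\cdot\|_{m,s}$ and $[\cdot]_m$. Define
\[
\CE_T(w)^2=\sup_{0\le\tau\le T}\|w\|_m^2+\int_0^T\|w\|_{m,1}^2\,d\tau+\jb{\al}\int_0^T[w_{\ne}]_m^2\,d\tau .
\]

\begin{proposition}\label{prop}
Let $m>1$ and $w_0\in L_0^2(m)$, and let $F\in L^2(0,T;H^{-1}(m))$ satisfy $\int F\,d\xi=0$. Let $w$ solve
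\begin{equation}\label{lin}
\pa_\tau w+\al\Lambda w=Lw+F,\qquad w(0)=w_0,
\end{equation}
and put $\CN=\|w_0\|_m+\|e^{\mu\tau}F\|_{L^2(0,T;H^{-1}(m))}$. Then
\begin{equation}\label{flat}
\CE_T(e^{\mu\tau}w^\flat)\lesssim\CN .
\end{equation}
If $m\le2$, or if $m>2$ and $\int\xi F\,d\xi=0$, then also
\begin{equation}\label{zest}
\sup_{0\le\tau\le T}e^{\mu\tau}|z(w)|\lesssim\ga_m(\al)\CN .
\end{equation}
\end{proposition}

For fixed $\al$ and $T$, the energy estimate and Gronwall's inequality show that $w$ depends continuously on $(w_0,F)$ in these norms. We may therefore assume that $w_0$ and $F$ are smooth and compactly supported, and extend $F$ by zero for $\tau>T$. Then $w$ is smooth and rapidly decreasing. The auxiliary equations below have unique solutions in $L^2_{\rm loc}([0,\infty);Y)$ with time derivative in $L^2_{\rm loc}([0,\infty);Y^*)$, which justifies all energy identities.

We prove \eqref{flat} mode by mode and sum the squares. In the next three subsections, $f$ and $F_n$ denote the $n$-th modes of $e^{\mu\tau}w$ and $e^{\mu\tau}F$, and $\CN_n$ is the corresponding part of $\CN$. Time integrals and suprema are taken over $(0,\infty)$.

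\subsection{The part with polynomial tail and the radial mode}

\begin{lemma}\label{lem:f1}
Let $n\ge1$, and let $\pa_\tau h+i\al n\Om h=(L_n+\mu-W)h+\Phi$ with $0\le W(r)\lesssim1+r^{-2}$. Then
\begin{equation}\label{mor}
\al n^2\int[h]_m^2\lesssim\sup\|h\|_m^2+\int\|h\|_{m,1}^2+\int\|\Phi\|_{m,-1}^2 .
\end{equation}
If $W\ge\CA$, then
\begin{equation}\label{f1}
\sup\|h\|_m^2+\int\|h\|_{m,1}^2+\al n^2\int[h]_m^2\lesssim\|h(0)\|_m^2+\int\|\Phi\|^2_{m,-1}.
\end{equation}
For $n=0$ and $W=\CA$, estimate \eqref{f1} holds without the third term on the left.
\end{lemma}
\begin{proof}
For $n\ge1$ we have $\|Wh\|_{m,-1}\lesssim\|h\|_{m,1}$. Lemma \ref{lem:B} gives
\[
\frac d{d\tau}B(h,h)+2c\al n^2[h]_m^2\lesssim\|h\|_{m,1}^2+\|\Phi\|_{m,-1}^2,
\]
and \eqref{mor} follows by integration. The term $i\al n\Om$ is skew-symmetric in $L^2(m)$. So, if $W\ge\CA$, Lemma \ref{lem:tail} bounds the first two terms in \eqref{f1}, and \eqref{mor} then bounds the third.
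\end{proof}

For $n=0$ write $f=f_1+f_2$, where
\[
\pa_\tau f_1=(L+\mu-\CA)f_1+F_0,\qquad\pa_\tau f_2=(L+\mu)f_2+\CA f_1,
\]
with $f_1(0)=f(0)$ and $f_2(0)=0$. Lemma \ref{lem:f1} controls $f_1$. The component of $f_2$ along $G$ is $G\int f_2=-G\int f_1$, and its $Y$ norm is $O(\|f_1\|_m)$. The component orthogonal to $G$ is bounded in $L^\infty X\cap L^2Y$ by \eqref{coerX}, because $\|\CA f_1\|_X\lesssim\|f_1\|_m$. This proves \eqref{flat} for $n=0$.

\subsection{Estimates for $n\ge2$}
Let $\kappa=\al n$. We write $f=f_1+f_2$ and $\psi_i=K_nf_i$, where
\begin{align}
\pa_\tau f_1+i\kappa\Om f_1&=(L_n+\mu-\CA)f_1+F_n,\label{sys1}\\
\pa_\tau f_2+i\kappa(\Om f_2-g\psi_2)&=(L_n+\mu)f_2+\CA f_1+i\kappa g\psi_1,\label{sys2}
\end{align}
with $f_1(0)=f(0)$ and $f_2(0)=0$. By \eqref{f1}, \eqref{ell} and \eqref{mono},
\begin{equation}\label{f1b}
\sup\|f_1\|_m^2+\int\|f_1\|_{m,1}^2+\kappa\int\big([f_1]_m^2+\|\jb{r}^{-1}\psi_1\|_{\dot H^1}^2\big)\lesssim\CN_n^2 .
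\end{equation}
The energy estimate for \eqref{sys2} in $X$ is
\begin{equation}\label{enX}
\frac d{d\tau}\|f_2\|_X^2+c\|f_2\|_Y^2\lesssim\|f_1\|_m^2+\kappa\|\jb{r}^{-1}\psi_1\|_{\dot H^1}[f_2]_3 .
\end{equation}
This suffices if $\al=0$. If $\al>0$, it shows that $f_2\in L^2(0,\infty;Y)$, with a bound that depends on $\kappa$.

Extend $f_2$ and its sources by zero for $\tau<0$. Since $f_2(0)=0$, equation \eqref{sys2} holds on the whole line. Its Fourier transform in $\tau$, divided by $\kappa$, is \eqref{res} with $\nu=1/\kappa$, $\phi=\hat\psi_1$ and $H=\CA\hat f_1$. Lemma \ref{lem:res} with $j=\max(m,3)$, Plancherel's theorem and \eqref{f1b} give
\[
\kappa\int[f_2]_j^2+\int\|f_2\|_Y^2\lesssim\kappa\int\|\jb{r}^{-1}\psi_1\|^2_{\dot H^1}+\int\|f_1\|_m^2\lesssim\CN_n^2 .
\]
The time integral of the right side of \eqref{enX} is now $O(\CN_n^2)$, so $\sup\|f_2\|_X\lesssim\CN_n$. Together with \eqref{mono}, this proves \eqref{flat} for $n\ge2$, uniformly in $n$.

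\subsection{Estimates for $n=1$}
Put
\[
I[f](r)=\int_0^rs^2f(s)\,ds,\qquad I_G=I[G']=r^3\Om',\qquad J=I[f]/I_G .
\]
Note that $-I_G\approx r^4\jb{r}^{-4}$. Define
\begin{align*}
\CT f&=f-G'J=r^{-2}I_GJ',\\
\CS h&=h+G'(r)\int_0^\infty\big(\mathbf 1_{s<r}-\chi(s)\big)\frac{s^2h(s)}{I_G(s)}\,ds .
\end{align*}
The operator $\CT$ is the wave operator of \cite[Section 4.1]{LWZ}, and the identities \eqref{inter} below are from that paper. We include a short verification, and we add the bounds in polynomial spaces.

\begin{lemma}\label{lem:T}
There is a function $V$ with $0<V(r)\lesssim r^{-2}$ such that, for smooth and rapidly decreasing $fe^{i\theta}$,
\begin{equation}\label{inter}
\CT(\Om f-gK_1f)=\Om\CT f,\qquad\CT L_1f=(L_1-V)\CT f .
\end{equation}
The difference $f-\CS\CT f$ is a constant multiple of $G'$. Both $\CT$ and $\CS$ are bounded for the norms $[\cdot]_m$ and $\|\cdot\|_{m,s}$, $s=-1,0,1$.
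\end{lemma}
\begin{proof}
Write $I=I[f]$ and $\psi=K_1f$, so that $(\psi/r)'=-I/r^3$. Differentiation in $r$ verifies
\[
I[\Om f-g\psi]=\Om I+I_G\frac\psi r,\qquad I[L_1f]=I''+\Big(\frac r2-\frac3r\Big)I'-\frac I2 .
\]
The first formula and $G'=-rg$ give the first identity in \eqref{inter}.

Let $p=I_G'/I_G$. Since $I_G'=-r^3g$, we have $p'+p^2=(\frac3r-\frac r2)p$. Hence
\[
I[L_1f]/I_G=J''+bJ'-\tfrac12J,\qquad b=2p-\tfrac3r+\tfrac r2 .
\]
Differentiate and substitute $J'=r^2h/I_G$, where $h=\CT f$. With $k=\frac2r-p$ this gives
\[
\CT L_1f=h''+(2k+b)h'+(k'+k^2+bk+b'-\tfrac12)h=L_1h+2p'h .
\]
So $V=-2p'$, and $|V|\lesssim r^{-2}$. For the sign, let $e=r^3g$. As $e'/e$ is strictly decreasing, $e'(r)\int_0^re<e(r)\int_0^re'=e(r)^2$, which means that $p'<0$.

When $h=\CT f$, the integral in the definition of $\CS h$ has $r$-derivative $J'$. It therefore differs from $J$ by a constant, which proves the second assertion.

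For the bounds we use the variable $t=\log r$. On mode $1$, the norm of $\dot H^\sigma$ is $\|r^{1-\sigma}f\|_{H^\sigma(dt)}$ for $\sigma=-1,0,1$. With respect to $ds/s$, the kernels of $\CT-1$ and $\CS-1$ are bounded respectively by
\[
C(s/r)^3e^{-r^2/8}\mathbf 1_{s<r}\qquad\text{and}\qquad C(r/s)\mathbf 1_{r<s\le2}+Ce^{-r^2/8}\mathbf 1_{1\le s<r}.
\]
Their derivatives $r\pa_r$ and $s\pa_s$ obey the same bounds on each side of the diagonal. After multiplication by $(r/s)^{1-\sigma}(\jb{r}/\jb{s})^j$, for any fixed $j\in\R$, all these functions are $O(e^{-|\log(r/s)|})$. By Schur's test, the resulting integral operators and their adjoints map $L^2(dt)$ to $H^1(dt)$. The jump on the diagonal contributes only a bounded multiplier to the derivative. Hence $\CT$ and $\CS$ are bounded for each norm $\|\jb{r}^jf\|_{\dot H^\sigma}$. It remains to recall that $H^1=L^2\cap\dot H^1$ and $H^{-1}=L^2+\dot H^{-1}$.
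\end{proof}

By \eqref{inter}, $h=\CT f$ solves the local equation
\begin{equation}\label{heq}
\pa_\tau h+i\al\Om h=(L_1+\mu-V)h+\CT F_1 .
\end{equation}
The operator $-L_1-\frac12$ is nonnegative in $X$, and $V>0$. Since $Y\subset X$ is compact, the form of $-L_1-\mu+V$ is coercive on $Y$.

Split $h=h_1+h_2$, where $h_1$ solves \eqref{heq} with $V+\CA$ in place of $V$ and $h_1(0)=h(0)$. Then $h_2$ solves \eqref{heq} with the source $\CA h_1$ in place of $\CT F_1$ and with zero data. Estimate \eqref{f1} controls $h_1$, and the energy estimate in $X$ controls $h_2$ in $L^\infty X\cap L^2Y$. Now \eqref{mor}, applied to $h$, gives $\CE_T(h)\lesssim\CN_1$. By Lemma \ref{lem:T} we have $f^\flat=(\CS h)^\flat$, and so $\CE_T(f^\flat)\lesssim\CN_1$. This completes the proof of \eqref{flat}.

\subsection{The translation modes}
We now prove \eqref{zest}. The Biot--Savart kernel is odd, so
\begin{equation}\label{mom}
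\int\xi\,\Lambda w\,d\xi=-\int(v^Gw+vG)\,d\xi=0 .
\end{equation}
If $m>2$ and $\int\xi F=0$, it follows that $\int\xi w=e^{-\tau/2}\int\xi w_0$. Therefore
\begin{equation}\label{zformula}
z(w)=\int\xi w^\flat\,d\xi-e^{-\tau/2}\int\xi w_0\,d\xi,
\end{equation}
and \eqref{zest} follows from \eqref{flat}.

Let $m\le2$ and $R=\jb{\al}^{1/2}$. Since $L+\frac12$ and $\Lambda$ annihilate $\na G$,
\[
\Big(\frac d{d\tau}+\frac12\Big)P_R(w)=P_R\big((L+\tfrac12)w^\flat\big)-\al P_R(\Lambda w^\flat)+P_R(F).
\]
The function $(L^*+\frac12)(\xi\chi_R)$, with $L^*=\Delta-\frac12\xi\cdot\na$, is $O(R)$ and is supported in $R\le r\le2R$. So the first term is $O(R^{2-m}\|w^\flat\|_m)$.

In the second term, \eqref{mom} allows us to replace $\chi_R$ by $\chi_R-1$. Let $v^\flat$ be the velocity of $w^\flat$, so that $\|v^\flat\|_{L^4}\lesssim\|w^\flat\|_m$. Integration by parts gives
\[
|P_R(\Lambda w^\flat)|\lesssim\int_{r\ge R}\big(r^{-1}|w^\flat|+G|v^\flat|\big)\,d\xi\lesssim R^{-m}\|w^\flat\|_m .
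\]
Finally $\|\jb{\xi}^{-m}\xi\chi_R\|_{H^1}\lesssim\ga_m(\al)$, so $P_R$ has norm $O(\ga_m(\al))$ on $H^{-1}(m)$.

Now $R^{2-m}+\al R^{-m}\lesssim\ga_m(\al)$ and $\mu<\frac12$. Integrating the differential equation and using \eqref{flat}, we get $e^{\mu\tau}|P_R(w)|\lesssim\ga_m(\al)\CN$. As $\kappa_Rz(w)=P_R(w^\flat)-P_R(w)$, this proves \eqref{zest}, and with it Proposition \ref{prop}.

\begin{proof}[Proof of Theorem \ref{linear}]
The upper bound is Proposition \ref{prop} with $F=0$. The lower bound is trivial if $m>2$ or if $\al$ is bounded. Let $1<m\le2$, let $\ep>0$ be small, and suppose that $R=\ep\al^{1/2}\ge2$. Take
\[
w_0=r^{1-2m}\mathbf 1_{1\le r\le R}\cos\theta,\qquad\Gamma^2=\int_1^Rr^{3-2m}\,dr .
\]
Then
\[
\|w_0\|_m\approx\Gamma,\qquad\int\xi_1w_0\,d\xi=\pi\Gamma^2,\qquad\|w_0\|_{5/2}\lesssim R^{9/2-2m}\lesssim R^{1/2}\Gamma^2 .
\]
Let $w=e^{\tau(L-\al\Lambda)}w_0$. Splitting the integral with the cutoff $\chi_{\sqrt\al}$, we find
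\[
\Big|\int\xi w^\flat\,d\xi\Big|\lesssim\al^{1/4}[w^\flat_{\ne}]_{5/2}+\al^{-1/4}\|w^\flat\|_{5/2}.
\]
By \eqref{flat} with weight $5/2$, the $L^2(0,1)$ norm of this quantity is at most
\[
C\al^{-1/4}\|w_0\|_{5/2}\le C\ep^{1/2}\Gamma^2 .
\]
Fix $\ep$ small. Then \eqref{zformula} gives $\sup_{\tau\le1}|z(w)|\gtrsim\Gamma^2$. Since $|z(w)|\lesssim\|w\|_m$ and $\Gamma\approx\ga_m(\al)$ for large $\al$, the lower bound follows.
\end{proof}

\section{Proof of Theorem \ref{main}}
We begin with the bounds needed for the quadratic term.

\begin{lemma}\label{lem:vel}
For $m>1$,
\[
\|v_{\ne}\|_{L^\infty}+\|w_{\ne}\|_{m-1}\lesssim[w_{\ne}]_m^{1/2}\|w\|_{m,1}^{1/2},\qquad|v_\rad|\lesssim\jb{r}^{-1}\|w\|_m .
\]
\end{lemma}
\begin{proof}
Let $(\varphi_j)_{j\ge0}$ be a radial dyadic partition of unity, with $\jb{r}\approx2^j$ on the support of $\varphi_j$. Let $v_j$ be the velocity of $\varphi_jw_{\ne}$. By Agmon's inequality,
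\[
\|v_j\|_{L^\infty}^2\lesssim\|v_j\|_{L^2}\|\na^2v_j\|_{L^2}\lesssim2^{j(2-m)}[w_{\ne}]_m\;2^{-jm}\|w\|_{m,1}.
\]
The square roots are summable because $m>1$. The bound on $\|w_{\ne}\|_{m-1}$ is the duality between $\dot H^{-1}$ and $\dot H^1$. The last bound follows from $|v_\rad|=r^{-1}|\int_0^rw_\rad\,s\,ds|$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We treat small and large circulation separately.

\medskip
\noindent{\it Case 1. $0\le\al\le1$.}
Apply Proposition \ref{prop} to \eqref{pert} with $F=-\dv(vw)$. If $m>2$, then $\int\xi F=\int vw=0$. Since $\|v\|_{L^\infty}\lesssim\|w\|_{m,1}$, the quantity
\[
E(T)=\sup_{\tau\le T}e^{\mu\tau}\|w\|_m+\|w\|_{L^2(0,T;H^1(m))}
\]
satisfies $E\lesssim\|w_0\|_m+E^2$. By continuity, $E\lesssim\|w_0\|_m$ for all $T$ if $\ep_0$ is small. This gives \eqref{orbital} with $q=0$, and \eqref{stab}. Estimate \eqref{damp} follows from \eqref{stab} and \eqref{mono}.

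\medskip
\noindent{\it Case 2. $\al\ge1$.}
We choose the centre $q(\tau)$ so that
\[
\tilde w(\tau)=\om(\tau,\cdot+q(\tau))-\al G\qquad\text{satisfies}\qquad z(\tilde w)=0 .
\]
We have $z(G(\cdot+q))=q+O(|q|^2)$, while $z(w_0(\cdot+q))$ and its derivative in $q$ are $O(\|w_0\|_m)$. Since $\|w_0\|_m\le2\ep_0\al$, the contraction principle gives $q(0)$ with $\al|q(0)|\lesssim\|w_0\|_m$. In particular $\|\tilde w(0)\|_m\lesssim\|w_0\|_m$.

The map $(\tau,q)\mapsto z(\om(\tau,\cdot+q))$ is $C^1$, and its Jacobian in $q$ is $\al\,\mathrm{Id}+O(\|\tilde w\|_m)$. By the implicit function theorem, $q$ extends as a $C^1$ curve as long as
\begin{equation}\label{boot}
\|\tilde w\|_m\le c_*\al
\end{equation}
for a small constant $c_*$. The estimates below bound $q'+q/2$ in $L^2$, so $q$ has a limit at the end of any bounded interval on which they hold.

Let $\tilde v$ be the velocity of $\tilde w$ and put $b=q'+q/2$. Using $\tilde v_\rad\cdot\na\tilde w_\rad=0$, we obtain from \eqref{NS}
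\begin{equation}\label{modeq}
\begin{gathered}
\pa_\tau\tilde w+\al\Lambda\tilde w=L\tilde w+\al b\cdot\na G+F,\\
F=\dv\big(b\tilde w-\tilde v_{\ne}\tilde w-\tilde v_\rad\tilde w_{\ne}\big).
\end{gathered}
\end{equation}
By Lemma \ref{lem:vel},
\begin{equation}\label{Fest}
\|F\|_{m,-1}\lesssim\big(|b|+[\tilde w_{\ne}]_m^{1/2}\|\tilde w\|_{m,1}^{1/2}\big)\|\tilde w\|_m .
\end{equation}
Applying $z$ to \eqref{modeq} gives $\al b=\al z(\Lambda\tilde w)-z(L\tilde w)-z(F)$. By \eqref{modes}, $z(\Lambda\tilde w)$ is the integral of $\tilde w$ against a constant multiple of
\[
\Psi=\Om\chi_1\xi^\perp-(-\Delta)^{-1}(g\chi_1\xi^\perp).
\]
This function is smooth, contains only the modes $\pm1$, and is a multiple of $\xi^\perp/r^2$ for $r\ge2$. As $m>1$, we have $\jb{r}^{2-m}\Psi\in\dot H^1$. Therefore
\[
|b|\lesssim[\tilde w_{\ne}]_m+\al^{-1}\|\tilde w\|_m+\al^{-1}\|F\|_{m,-1}.
\]
Insert this in \eqref{Fest} and absorb the last term by \eqref{boot}. With $E(T)=\CE_T(e^{\mu\tau}\tilde w)$ we arrive at
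\[
\|e^{\mu\tau}F\|_{L^2(0,T;H^{-1}(m))}\lesssim\al^{-1/4}E(T)^2 .
\]

Let $a'+a/2=\al b$ with $a(0)=0$. Then $\tilde w-a\cdot\na G$ solves \eqref{lin}, and $(\tilde w-a\cdot\na G)^\flat=\tilde w$. Hence \eqref{flat} yields
\[
E(T)\le C_1\|w_0\|_m+C_1\al^{-1/4}E(T)^2 .
\]
The function $E$ is continuous, and we may assume that $E(0)\le C_1\|w_0\|_m$. If $\ep_0$ is small, \eqref{small} implies $E(T)\le2C_1\|w_0\|_m\le c_*\al/2$. Thus \eqref{boot} never fails, the curve $q$ is global, and \eqref{orbital} holds.

Let $m>2$. The first moment of $\om$ equals $e^{-\tau/2}\int\xi w_0$, so
\begin{equation}\label{centre}
\al q(\tau)=e^{-\tau/2}\int\xi w_0\,d\xi-\int\xi\tilde w\,d\xi .
\end{equation}
Hence $\al|q|\lesssim e^{-\tau/2}\|w_0\|_m$, and in particular $|q|\le1$. Translating back gives \eqref{stab}.

Finally let $m>3$ and $\int\xi w_0=0$. Then $\jb{r}^{2-m}\xi\in\dot H^1$, and \eqref{centre} gives $\al|q|\lesssim[\tilde w_{\ne}]_m$. Since $v=\al(v^G(\cdot-q)-v^G)+\tilde v(\cdot-q)$, we have
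\[
\|v-\tilde v\|_{L^2}\lesssim|q|(\al+\|\tilde w\|_{L^2})\lesssim\al|q| .
\]
It follows that $\|v_{\ne}\|_{L^2}\lesssim[\tilde w_{\ne}]_m$, and the bound on $E$ gives \eqref{damp}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}
The perturbation makes a small disc rotate rigidly and places two shielded vortices in it. Choose $0<b<\frac14$ with $1-3b<\beta$, and let $\ell=\al^{-b}$. Note that $\al\ell^4\to\infty$.

Fix a nonzero radial function $h\in C_c^\infty(B_{1/2})$ with zero integral, and a nonzero function $0\le h_1\in C_c^\infty((3,4))$. Set $w_0^\al=w^a+w^b$, where
\begin{align*}
w^a&=\al\,(G(0)-G)\,\chi_{2\ell}-k\al\ell^2h_1(r/\ell),\\
w^b&=\al\ell^2\big(h(\xi/\ell-e_1)+h(\xi/\ell+e_1)\big),
\end{align*}
and the number $k=O(1)$ is chosen so that $\int w^a=0$. The function $w_0^\al$ is even and has zero integral. Moreover
\[
\|w_0^\al\|_m\lesssim\al\ell^3=o(\al^\beta).
\]

In $B_{2\ell}$ the radial vorticity $\al G+w^a$ is constant, so its flow there is the rigid rotation with angular velocity $\al\Om(0)$. Each of the two pieces of $w^b$ is radial about its own centre and has zero integral. Its velocity is therefore tangent to its level sets and vanishes outside the disc of radius $\ell/2$ about that centre. Let $w^*(\tau)$ be $w_0^\al$ rotated by the angle $\al\Om(0)\tau$, and let $v^*$ be its velocity. It follows that
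\[
\pa_\tau w^*+\al\Lambda w^*+v^*\cdot\na w^*=0 .
\]
Both $w^*$ and $v^*$ are supported in $\overline{B_{4\ell}}$, and
\[
|\na^jw^*|\lesssim\al\ell^{2-j}\quad(j\le2),\qquad|v^*|\lesssim\al\ell^3,\qquad\|v^*_{\ne}\|_{L^2}=c_h\al\ell^4,
\]
where $c_h>0$ depends only on $h$.

The solution $w$ of \eqref{pert} belongs to $C([0,\infty);X)$ by \cite[Proposition 1.1]{Ga2}. The error $\eta=w-w^*$, with velocity $v^\eta$, solves
\[
\pa_\tau\eta+\al\Lambda\eta+(v^*+v^\eta)\cdot\na\eta+v^\eta\cdot\na w^*=L\eta+Lw^*,\qquad\eta(0)=0 .
\]
By uniqueness $\eta$ is even, so $v^\eta$ is odd. Poincar\'e's inequality then gives
\begin{equation}\label{poinc}
\|v^\eta\|_{L^2(B_{4\ell})}\lesssim\ell\|\na v^\eta\|_{L^2}\lesssim\ell\|\eta\|_X .
\end{equation}
Take the product of the equation with $\eta$ in $X$. The term $\al\Lambda\eta$ drops out. The transport term equals $-\frac14\int(v^*+v^\eta)\cdot\xi\,\eta^2G^{-1}$, which is bounded by
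\[
C\al\ell^4\|\eta\|_X^2+C\|v^\eta\|_{L^\infty}\|\eta\|_X\|\eta\|_Y .
\]
The term $v^\eta\cdot\na w^*$ contributes $O(\al\ell^2\|\eta\|_X^2)$ by \eqref{poinc}, and $\|Lw^*\|_X\lesssim\al\ell$. Since $\jb{L\eta,\eta}_X\le-c\|\eta\|_Y^2+C\|\eta\|_X^2$, we obtain
\[
\frac d{d\tau}\|\eta\|_X^2\lesssim\big(\al\ell^2+\|v^\eta\|_{L^\infty}^2\big)\|\eta\|_X^2+\al .
\]

Fix $K\ge1$ and let $T=K/(\al\ell^2)$, which is less than $1$ for large $\al$. As long as $\tau\le T$ and $\|v^\eta\|_{L^\infty}^2\le\al\ell^2$, Gronwall's inequality gives $\|\eta\|_X\le C_K/\ell$. The maximum principle for \eqref{NS} gives $\|\eta\|_{L^\infty}\lesssim\al$ for $\tau\le1$. Choose $p>2$ so that $\vartheta=1-2/p$ satisfies $2\vartheta<1-4b$. Then
\[
\|v^\eta\|^2_{L^\infty}\lesssim\|\eta\|_{L^1}^2+\|\eta\|_{L^p}^2\le C_K\,\ell^{-2}\al^{2\vartheta}=o(\al\ell^2).
\]
By continuity, $\|\eta\|_X\le C_K/\ell$ on all of $[0,T]$ when $\al$ is large.

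Averaging over rotations is an orthogonal projection in $L^2(B_{4\ell})$. Hence \eqref{poinc} yields, for $\tau\le T$ and large $\al$,
\[
\|v_{\ne}\|_{L^2}\ge c_h\al\ell^4-C_K\ge\tfrac12c_h\al\ell^4 .
\]
Consequently
\[
\liminf_{\al\to\infty}\frac\al{\|w_0^\al\|_m^2}\int_0^1\|v_{\ne}\|_{L^2}^2\,d\tau\ge c\,\frac{\al T\,(\al\ell^4)^2}{(\al\ell^3)^2}=cK,
\]
with $c>0$ independent of $K$. The data do not depend on $K$, and $K$ is arbitrary. This proves Theorem \ref{sharp}. \qed

\begin{thebibliography}{99}

\bibitem{BCV} J. Bedrossian, M. Coti Zelati and V. Vicol, Vortex axisymmetrization, inviscid damping, and vorticity depletion in the linearized 2D Euler equations, \emph{Ann. PDE} 5 (2019).

\bibitem{BHIW} J. Bedrossian, S. He, S. Iyer and F. Wang, Stability threshold of nearly-Couette shear flows with Navier boundary conditions in 2D, \emph{Comm. Math. Phys.} 406 (2025).

\bibitem{Caf} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, \emph{Comm. Pure Appl. Math.} 33 (1980), 651--666.

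\bibitem{CDL} C. Cao, R.-J. Duan and Z.-G. Li, Time-velocity decay of solutions to the non-cutoff Boltzmann equation in the whole space, arXiv preprint, 2024.

\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, Transition threshold for the 2-D Couette flow in a finite channel, \emph{Arch. Ration. Mech. Anal.} 238 (2020), 125--183.

\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, Linear inviscid damping and enhanced dissipation for monotone shear flows, \emph{Comm. Math. Phys.} 400 (2023).

\bibitem{DG} A.-L. Dalibard and Th. Gallay, Viscous evolution of a point vortex in a half-plane, arXiv:2603.21796.

\bibitem{De} W. Deng, Pseudospectrum for Oseen vortices operators, \emph{Int. Math. Res. Not.} (2013); arXiv:1109.4798.

\bibitem{Ga1} Th. Gallay, Stability and interaction of vortices in two-dimensional viscous flows, \emph{Discrete Contin. Dyn. Syst. Ser. S} 5 (2012); arXiv:1203.0846.

\bibitem{Ga2} Th. Gallay, Enhanced dissipation and axisymmetrization of two-dimensional viscous vortices, \emph{Arch. Ration. Mech. Anal.} 230 (2018), 939--975; arXiv:1707.05525.

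\bibitem{GM} Th. Gallay and Y. Maekawa, Existence and stability of viscous vortices, in \emph{Handbook of Mathematical Analysis in Mechanics of Viscous Fluids}, Springer; arXiv:1610.08384.

\bibitem{GR} Th. Gallay and L. M. Rodrigues, Sur le temps de vie de la turbulence bidimensionnelle, \emph{Ann. Fac. Sci. Toulouse Math.} 17 (2008).

\bibitem{GS} Th. Gallay and V. \v Sver\'ak, Arnold's variational principle and its application to the stability of planar vortices, \emph{Anal. PDE} 17 (2024); arXiv:2110.13739.

\bibitem{GW1} Th. Gallay and C. E. Wayne, Invariant manifolds and the long-time asymptotics of the Navier--Stokes and vorticity equations on $\R^2$, \emph{Arch. Ration. Mech. Anal.} 163 (2002), 209--258.

\bibitem{GW2} Th. Gallay and C. E. Wayne, Global stability of vortex solutions of the two-dimensional Navier--Stokes equation, \emph{Comm. Math. Phys.} 255 (2005), 97--129.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).

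\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966), 258--279.

\bibitem{LWZ} T. Li, D. Wei and Z. Zhang, Pseudospectral and spectral bounds for the Oseen vortices operator, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020); arXiv:1701.06269.

\bibitem{Ma} Y. Maekawa, Spectral properties of the linearization at the Burgers vortex in the high rotation limit, \emph{J. Math. Fluid Mech.} 13 (2011), 515--532.

\end{thebibliography}
\end{document}
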